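\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\phin}{\phi^{\mathrm{in}}}
\newcommand{\phout}{\phi^{\mathrm{out}}}

\title{Carleson operators with rational and meromorphic phases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
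The polynomial Carleson theorem bounds a singular integral that is maximally modulated by all polynomials of a given degree. We prove the same for all real rational functions of a given degree, on $L^p$ for every $1<p<\infty$. In higher dimensions the result holds for a homogeneous kernel precisely when the kernel is odd. On the line it extends to every family of meromorphic phases that is definable in an o-minimal structure. The proof rests on a local form of the axiomatic description of modulation functions due to Becker, van Doorn, Jamneshan, Srivastava and Thiele.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A singular integral stays bounded when its kernel is multiplied by a polynomial oscillation, and the bound does not depend on the coefficients of the polynomial. Stein and Wainger \cite{SW70} proved this for convolution with $e^{iP(t)}/t$. Ricci and Stein \cite{RS} allowed polynomials in both variables of the kernel. The strongest statement of this kind lets the polynomial depend arbitrarily on the output point and concerns the operator
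\begin{equation*}
 f\mapsto \sup_{\deg P\le d}\Big|\,\mathrm{p.v.}\!\int e^{iP(t)}f(x+t)\,\frac{dt}{t}\Big|\,.
\end{equation*}
For $d=1$ its boundedness is the theorem of Carleson and Hunt \cite{Car,Hunt}. For general $d$ it was conjectured by Stein and proved by Lie \cite{Lie}.

The Hilbert transform commutes with the unitary action of all orientation preserving M\"obius maps of the line. The smallest linear space of phases that contains the linear ones and respects this symmetry is the space of real rational functions. Folch-Gabayet and Wright \cite{FW03,FW12} extended the convolution estimate to rational phases, with bounds that depend only on the degree. This leaves the question whether Carleson's theorem holds for rational phases. The difficulty is that the poles move with the output point and may be at any distance from it.

In this paper we answer the question affirmatively. Our starting point is an idea of Becker, van Doorn, Jamneshan, Srivastava and Thiele \cite{BDJST}: a Carleson theorem needs no algebraic structure of the phases, only a metric on them for each ball that controls both oscillation and cancellation. Their theorem does not apply to rational functions, even to those without real poles. For example, with $\lambda$ large and then $\varepsilon$ small, the phase $\lambda\varepsilon^2/(t^2+\varepsilon^2)$ has large oscillation on $[-1,1]$ but produces no cancellation. We therefore let the set of admissible phases, and not only the metric, depend on the interval. Theorem \ref{thm-local} below is a Carleson theorem for such local systems.

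We turn to the precise statements. Write $e(r)=e^{ir}$. Let $\mathcal R_d$ be the set of quotients of two real polynomials on $\R^k$ of degree at most $d$, with denominator not identically zero. For $\Omega\in L^1(S^{k-1})$ define
\begin{equation*}
 T_{\Omega,d}f(x):=\sup_{R\in\mathcal R_d}\ \sup_{0<r_1<r_2}
 \Big|\int_{r_1<|t|\le r_2} e(R(t))f(x+t)\frac{\Omega(t/|t|)}{|t|^k}\,dt\Big|\,.
\end{equation*}

\begin{theorem}[rational Carleson]\label{thm-rational}
For all $d\ge2$ and $1<p<\infty$ there is a constant $C_{d,p}$ such that the following holds in every dimension $k\ge1$. If $\Omega\in L^1(S^{k-1})$ is odd, then for all $f\in C_c(\R^k)$
\begin{equation*}
 \|T_{\Omega,d}f\|_p\le C_{d,p}\|\Omega\|_1\|f\|_p\,.
\end{equation*}
If $\Omega$ is not odd, then $T_{\Omega,d}f$ is infinite on a ball for some $f\in C_c(\R^k)$.
\end{theorem}

For the second theorem, fix an o-minimal expansion of the real field; see \cite{vdD,DM}. A family $(\phi_\xi)_{\xi\in\Xi}$ of meromorphic functions on the unit disc $\D$, with $\Xi$ a subset of a Euclidean space, is called definable if the set
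\[
 \{(\xi,z,\phi_\xi(z)):\ \xi\in\Xi,\ z\in\D \text{ is not a pole of }\phi_\xi\}
\]
is definable. It is called tame if in addition $\phi_\xi(\bar z)=\overline{\phi_\xi(z)}$. For a tame family $\cF$ define
\begin{equation}\label{def-TF}
 T_{\cF}f(x):=\sup_{\phi\in\cF}\ \sup_{0<r_1<r_2\le 1/2}
 \Big|\int_{r_1<|t|\le r_2} e(\phi(t))f(x+t)\,\frac{dt}{t}\Big|\,.
\end{equation}

\begin{theorem}[meromorphic Carleson]\label{thm-mero}
For every tame family $\cF$ and every $1<p<\infty$, the operator $T_\cF$ is bounded on $L^p(\R)$.
\end{theorem}

The real rational functions of degree at most $d$ form a tame family, and a reader interested only in these may replace ``definable'' by ``semialgebraic'' throughout. Another example, definable in $\R_{\mathrm{an}}$, consists of the functions $\lambda F(\xi,\cdot)/G(\xi,\cdot)$. Here $\lambda\in\R$ is arbitrary, $\xi$ runs through the points of a compact cube $K$ with $G(\xi,\cdot)\not\equiv0$, and $F,G$ are holomorphic near $K\times\overline{\D}$ and real at real points.

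Analyticity on the real interval cannot replace meromorphy on a fixed disc, even for algebraic phases. Indeed, the phases $\lambda(t+\sqrt{t^2+\varepsilon^2})$ tend to $2\lambda\max(t,0)$ as $\varepsilon\to0$. For this limit, $f=1$ on $[x-1,x+1]$, $r_1=1/\lambda$ and $r_2=1/2$, the integral in \eqref{def-TF} has size $\log\lambda$.

We next state the axioms. A dyadic grid $\cD$ is a translate of a dilate of the standard collection of dyadic intervals. Let $a\ge1$ and let $\Theta$ be a set of real valued functions, each defined on some subset of $\R$. A local system assigns to each $I\in\cD$ a set $\Theta_I\subset\Theta$ of functions that are defined and continuous on $I$, and a pseudometric $d_I$ on $\Theta_I$. We require for each child $J$ of $I$ that $\Theta_I\subset\Theta_J$ and that, for all $\vartheta,\theta\in\Theta_I$,
\begin{gather}
 \sup_{x,y\in I}|(\vartheta-\theta)(x)-(\vartheta-\theta)(y)|\le d_I(\vartheta,\theta)\,,\label{ax-osc}\\
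 d_J(\vartheta,\theta)\le \tfrac12 d_I(\vartheta,\theta)\,,\label{ax-half}\\
 \Big|\int_J e(\vartheta-\theta)\Big|\le 2^a|J|\,(1+d_I(\vartheta,\theta))^{-1/a}\,.\label{ax-canc}
\end{gather}
These are dyadic counterparts of three of the axioms in \cite{BDJST}. The upper doubling axiom and the covering axiom of that paper are not assumed.

Put $h=\mathbf 1_{[1/2,1)}-\mathbf 1_{[0,1/2)}$ and $\tilde h=2\cdot\mathbf 1_{[1/4,3/4)}-\mathbf 1_{[0,1)}$, and let $h_I,\tilde h_I$ be their $L^2$ normalized affine copies on $I$. Define
\begin{equation}\label{def-S}
 Sf(x):=\sup_{x\in I_1\subset I_2}\ \sup_{\vartheta\in\Theta_{I_2}}
 \Big|\sum_{I_1\subset I\subset I_2}\tilde h_I(x)\int e(\vartheta)fh_I\Big|\,,
\end{equation}
where all intervals belong to $\cD$ and an empty supremum is zero.

\begin{theorem}[local dyadic Carleson]\label{thm-local}
For every local system and every $1<p<\infty$ we have $\|Sf\|_p\le C_{a,p}\|f\|_p$.
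\end{theorem}

We mention two special cases of Theorem \ref{thm-rational}. Taking $R(t)=R_0(x,x+t)$ with $R_0$ rational in both variables gives the theorem of Ricci and Stein for rational phases and odd kernels, uniformly in the coefficients. By Plancherel's theorem in the second variable, the case $k=1$ gives $L^2(\R^2)$ bounds for the truncated Hilbert transforms along curves $(x+t,y+\gamma_x(t))$, where $\gamma_x\in\mathcal R_d$ depends measurably on $x$.

Several other classes of phases have been treated before. Stein and Wainger \cite{SW01} bounded the supremum over polynomials without linear term, and Guo \cite{Guo} considered fractional monomials. Zorin-Kranich \cite{ZK} extended Lie's theorem to higher dimensions and general Calder\'on--Zygmund kernels. Pan \cite{Pan} obtained bounds for multiples $\lambda\Phi(x,y)$ of an analytic phase that are uniform in $\lambda$, without a supremum. Mnatsakanyan \cite{Mn} handled arguments of Blaschke products under conditions on their zeros. More recently, the theorem of \cite{BDJST} was applied to polynomial Wiener--Wintner theorems in \cite{BJT}, kernels of low regularity were treated in \cite{BD}, and resonant Radon variants in \cite{HL}. We know of no earlier Carleson theorem in which the poles of the phase are free to vary.

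Our proof of Theorem \ref{thm-local} follows the plan of Fefferman \cite{Fef}, as developed in \cite{Lie,ZK,BDJST}: sort by density, estimate single scales by $TT^*$, and organize the rest into almost orthogonal trees. It departs from these works in that the set of phases is never partitioned. Each piece of the operator is instead shared equally among all trees that could claim it. Separation of the trees then comes from a harmonic sum, which resembles the one in the random partitions of Calinescu, Karloff and Rabani \cite{CKR}. No earlier Carleson theorem is used. The operator \eqref{def-S} is built on Petermichl's dyadic shift \cite{Pet}. The splitting of scales along the moduli of the poles is modelled on \cite{FW03}, and the argument in Section \ref{sec-singular} adapts the $TT^*$ method of \cite{SW01}.

\section{Proof of the main theorems, overview}\label{sec-overview}

We first deduce Theorem \ref{thm-rational} from Theorem \ref{thm-mero}. In one dimension, $\mathcal R_d$ is tame and invariant under dilations, so the restriction $r_2\le1/2$ in \eqref{def-TF} can be removed. In higher dimensions we use the method of rotations \cite{CZ}. For odd $\Omega$, the integral defining $T_{\Omega,d}$ equals
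\[
 \frac12\int_{S^{k-1}}\Omega(\omega)\int_{r_1<|t|\le r_2}e(R(t\omega))f(x+t\omega)\,\frac{dt}{t}\,d\omega\,.
\]
For almost every $\omega$ the function $t\mapsto R(t\omega)$ is rational of degree at most $d$. Minkowski's inequality and the one dimensional bound on the lines parallel to $\omega$ give the estimate.

If $\Omega$ is not odd, there is a real symmetric matrix $A$ with
\[
 c:=\int_{S^{k-1}}\Omega(\omega)e(\omega\cdot A\omega)\,d\omega\ne0\,.
\]
Otherwise, differentiation at $A=0$ would show that $\Omega$ annihilates all even polynomials. Take $R(t)=t\cdot At/|t|^2$ and $f=1$ on $B(0,2)$. For $|x|<1$ the integral over $r_1<|t|\le1$ equals $c\log(1/r_1)$, so $T_{\Omega,d}f(x)=\infty$.

The rest of this section reduces Theorems \ref{thm-mero} and \ref{thm-local} to four propositions. Each is proved in a later section, using only the notation and statements of the present one. We write $M$ for the uncentred Hardy--Littlewood maximal operator and $\langle f\rangle_I$ for the mean of $f$ on $I$. Implicit constants and the small constants $\epsilon>0$ may depend on the family $\cF$, on $a$, and on Lebesgue exponents.

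\subsection{Cancellation for tame families}

The following estimate is proved in Section \ref{sec-vdc}. It is the only place where o-minimality is used.

\begin{proposition}[tame van der Corput]\label{prop-vdc}
For every tame family there is an integer $m\ge1$ such that each member $\Phi$ has at most $m$ poles, counted with multiplicity, and satisfies the following. Let $w\in\C$ with $|w|\le1/2$ and $0<\eta\le1$, and assume that all poles of $\Phi$ have distance at least $\eta$ from $w$. Then for every interval $J\subset[-1/2,1/2]$
\begin{equation*}
 \Big|\int_Je(\Phi)\Big|\lesssim(1+\eta^m|\Phi'(w)|)^{-1/(m+1)}\,.
\end{equation*}
\end{proposition}

Fix a tame family $\cF$ and let $m$ be its integer from Proposition \ref{prop-vdc}. Let $\cF^+$ consist of the functions $\phi-R$ with $\phi\in\cF$ and $R$ real rational of degree at most $m$. Let $\cF^*$ consist of the functions
\[
 z\mapsto\psi_1(c_1+\rho z)-\psi_2(c_2+\rho z)\,,\qquad \psi_i\in\cF^+,\quad c_i\in\R,\quad 0<\rho\le1-|c_i|\,.
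\]
Both families are tame. Let $b$ be the integer of Proposition \ref{prop-vdc} for $\cF^*$.

\subsection{Regular and singular scales}\label{subsec-scales}

For $\phi\in\cF$ and an integer $s<0$ set
\[
 T^\phi_sf(x):=\int_{2^s<|t|\le2^{s+1}}e(\phi(t))f(x+t)\,\frac{dt}t\,,
\]
so that $|T_s^\phi f|\lesssim Mf$. Up to an error $O(Mf)$, each integral in \eqref{def-TF} is a sum of $T^\phi_sf$ over consecutive $s$.

The numbers $0$, $1$ and the moduli of the poles of $\phi$ divide $[0,1]$ into at most $m+1$ gaps $(\rho_-,\rho_+)$. We say that $s$ belongs to such a gap if
\begin{equation}\label{eq-gap}
 2^{10}\rho_-\le2^s\le2^{-10}\rho_+\,.
\end{equation}
Only $O(m)$ scales belong to no gap, and these contribute $O(Mf)$.

Fix a gap. Write $\phi=\phin+\phout$, where $\phin$ is the sum of the principal parts of $\phi$ at its poles of modulus at most $\rho_-$. Then $\phin$ is real rational of degree at most $m$ and vanishes at infinity, while $\phout\in\cF^+$ is holomorphic for $|z|<\rho_+$. For $r>\rho_-$ put
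\[
 \Delta(r):=\max_{|z|=r}|\phin(z)|\,.
\]
By the maximum principle for $z\phin(z)$ outside a disc, $r\Delta(r)$ is nonincreasing. A scale $s$ in the gap is called regular if $\Delta(2^s)\le1$. Otherwise it is called singular, and its index is the integer $l\ge0$ with
\begin{equation}\label{eq-index}
 2^l\le\min\big(\Delta(2^s),\,2^s/\rho_-\big)<2^{l+1}\,.
\end{equation}
Here $2^s/0=\infty$. Each gap has at most two singular scales of a given index. Let $T^{(l)}f$ be the supremum of $|T_s^\phi f|$ over all $\phi\in\cF$ and all singular scales $s$ of $\phi$ with index $l$. The next proposition is proved in Section \ref{sec-singular}.

\begin{proposition}[singular scales]\label{prop-singular}
We have $\|T^{(l)}f\|_2\lesssim2^{-\epsilon l}\|f\|_2$.
\end{proposition}

Since $T^{(l)}f\lesssim Mf$, interpolation gives exponential decay on $L^p$ for every $1<p<\infty$. This takes care of all singular scales.

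The regular scales of a gap are consecutive, and the sum of $\Delta(2^s)$ over them is at most $2$. Replacing $\phi$ by $\phout$ at these scales therefore costs $O(Mf)$. For Theorem \ref{thm-mero} it remains to bound the supremum of
\begin{equation}\label{eq-regular}
 \Big|\int_{r_1<|t|\le r_2}e(\psi(t))f(x+t)\,\frac{dt}t\Big|
\end{equation}
over $0<r_1<r_2\le2^{-9}$ and all $\psi\in\cF^+$ without poles in $|z|<2^9r_2$.

\subsection{Passing to the dyadic model}

Let $\Theta$ be the set of functions $\psi(\cdot-x_0)$ with $\psi\in\cF^+$ and $x_0\in\R$. For an interval $I$ with centre $c_I$, let such a function belong to $\Theta_I$ if the closed disc $|z-c_I|\le2|I|$ lies in $x_0+\D$ and contains none of its poles. Put
\[
 d_I(\vartheta,\theta):=|I|\sup_I|\vartheta'-\theta'|\,.
\]
The inclusions $\Theta_I\subset\Theta_J$ and the properties \eqref{ax-osc} and \eqref{ax-half} are immediate. For $\vartheta,\theta\in\Theta_I$, the function $\Phi(z)=(\vartheta-\theta)(c_I+2|I|z)$ lies in $\cF^*$ and has no poles, and $|\Phi'(w)|=2d_I(\vartheta,\theta)$ for some $w\in[-1/4,1/4]$. Proposition \ref{prop-vdc} with $\eta=1$ gives \eqref{ax-canc}. Thus we have a local system on every grid, with $a$ depending only on $\cF$.

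Let $\cD^{\sigma,\gamma}$ be the image of the standard grid under $x\mapsto\sigma(x+\gamma)$, and let $S^{\sigma,\gamma}$ be the corresponding operator \eqref{def-S}. The function $\kappa(t)=\int\tilde h(v)h(v+t)\,dv$ is odd, bounded by $1$, supported in $[-1,1]$, and satisfies $\int_0^1\kappa=1/8$. For $r_2\le1$ we compute
\[
 \int_1^2\!\!\int_0^1\sum_{\substack{I\in\cD^{\sigma,\gamma}\\ r_1<|I|\le r_2}}\tilde h_I(x)h_I(x+t)\,d\gamma\,\frac{d\sigma}\sigma
 =\int_{r_1}^{r_2}\kappa\Big(\frac tr\Big)\frac{dr}{r^2}
 =\frac1t\int_{|t|/r_2}^{|t|/r_1}\kappa(v)\,dv\,.
\]
The right side differs from $(8t)^{-1}\mathbf 1_{r_1<|t|\le r_2}$ by at most $r_1^{-1}\mathbf 1_{|t|\le r_1}+r_2^{-1}\mathbf 1_{|t|\le r_2}$. In the situation of \eqref{eq-regular}, the function $\psi(\cdot-x)$ lies in $\Theta_I$ whenever $x\in I$ and $|I|\le r_2$. Hence \eqref{eq-regular} is bounded by a constant times
\[
 Mf(x)+\int_1^2\!\!\int_0^1S^{\sigma,\gamma}f(x)\,d\gamma\,\frac{d\sigma}\sigma\,.
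\]
The integrand is measurable in $(\sigma,\gamma,x)$, being lower semicontinuous off a null set. So Theorem \ref{thm-local} completes the proof of Theorem \ref{thm-mero}.

\subsection{Linearization and localization}

We turn to Theorem \ref{thm-local}. Call a collection of intervals a chain if it is empty or of the form $\{I\in\cD:I_1\subset I\subset I_2\}$. The line is the union of two increasing sequences of dyadic intervals. By monotone convergence we may therefore restrict \eqref{def-S} to subintervals of some $I_0\in\cD$ whose lengths are bounded below. The supremum is then a step function. We choose parameters that attain half of it on each step. This gives a step function $Q$ with values in $\Theta$ and chains $\cI(x)$ of intervals containing $x$, with $Q(x)\in\Theta_I$ for all $I\in\cI(x)$. We replace $\Theta$ by the finite range of $Q$. For $I\in\cI(x)$ write
\[
 S_If(x):=\tilde h_I(x)\int e(Q(x)(y))f(y)h_I(y)\,dy\,,
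\]
and note that $|S_If(x)|\le\langle|f|\rangle_I$. By duality we need to bound
\[
 \Lambda(f,g):=\int g(x)\sum_{I\in\cI(x)}S_If(x)\,dx\,.
\]

Fix $1<q<\min(p,2)$. Let $\cG\ni I_0$ be a finite collection of dyadic subintervals of $I_0$ that contains all ancestors in $I_0$ of its elements. We will prove the following local estimate: if $\cI(x)\subset\cG$ for all $x$ and
\begin{equation}\label{eq-good}
 \langle|f|^q\rangle_I\le1\,,\qquad\langle|g|\rangle_I\le1\qquad\text{for all }I\in\cG\,,
\end{equation}
then
\begin{equation}\label{eq-local}
 |\Lambda(f,g)|\lesssim|I_0|\,.
\end{equation}

This suffices by the usual stopping time argument for sparse bounds, compare \cite{CCDO}. For general $f,g$, consider the maximal dyadic $J\subset I_0$ on which the mean of $|f|^q$ or of $|g|$ exceeds four times the corresponding mean on $I_0$. Their total length is at most $|I_0|/2$. The terms of $\Lambda$ with $I$ contained in no such $J$ are bounded by \eqref{eq-local}, after normalizing $f$ and $g$. We repeat this inside each $J$. We obtain intervals $J$ with pairwise disjoint subsets $F_J\subset J$, $|F_J|\ge|J|/2$, such that
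\[
 |\Lambda(f,g)|\lesssim\sum_J|F_J|\langle|f|^q\rangle_J^{1/q}\langle|g|\rangle_J
 \le\int(M|f|^q)^{1/q}Mg\lesssim\|f\|_p\|g\|_{p'}\,.
\]

From now on we assume \eqref{eq-good} and $\cI(x)\subset\cG$. We may also assume that $|I_0|=1$ and that $f,g$ are supported in $I_0$. Let $d\mu=|g|\,dx$, so that $\mu(I)\le|I|$ for $I\in\cG$.

\subsection{Partition into levels}

A tile is an element $\fu=(J_\fu,\vartheta_\fu)$ with $J_\fu\in\cG$ and $\vartheta_\fu\in\Theta_{J_\fu}$. For $n\ge0$ set $\lambda_n:=2^{an}$ and
\[
 E_n(\fu):=\{x\in J_\fu:\ Q(x)\in\Theta_{J_\fu},\ d_{J_\fu}(Q(x),\vartheta_\fu)\le\lambda_n\}\,.
\]
The tile is called $n$-heavy if $\mu(E_n(\fu))>2^{-n}|J_\fu|$. There are no $0$-heavy tiles.

A pair is an element $(x,I)$ with $I\in\cI(x)$. Its level is the least $n$ for which there is an $n$-heavy tile $\fu$ with
\begin{equation}\label{eq-reach}
 I\subset J_\fu\,,\qquad d_I(Q(x),\vartheta_\fu)\le\lambda_n\,.
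\end{equation}
For $\mu$-almost every $x$, the set $I\cap\{Q=Q(x)\}$ has positive $\mu$-measure for all $I\in\cI(x)$. The tile $(I,Q(x))$ is then $n$-heavy for large $n$, so the level is finite. Let $\cI_n(x)$ be the set of $I$ for which $(x,I)$ has level $n$. By \eqref{ax-half}, condition \eqref{eq-reach} persists when $I$ shrinks. Hence $\cI_n(x)$ is a chain.

The next two propositions are proved in Sections \ref{sec-single} and \ref{sec-forest}.

\begin{proposition}[single scale]\label{prop-single}
For $n\ge1$ let $W_nf(x):=\max_{I\in\cI_n(x)}|S_If(x)|$. Then
\[
 \int W_nf\,d\mu\lesssim2^{-\epsilon n}\,.
\]
\end{proposition}

\begin{proposition}[forest]\label{prop-forest}
For $n\ge1$ we have
\begin{equation}\label{eq-forest}
 \Big|\int g(x)\sum_{I\in\cI_n(x)}S_If(x)\,dx\Big|\lesssim2^{-\epsilon n}\,.
\end{equation}
\end{proposition}

Summing \eqref{eq-forest} over $n$ gives \eqref{eq-local}, and hence Theorem \ref{thm-local}.

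\subsection{The density lemma}

Both propositions use the minimality of the level through the following lemma. It is a version of the density estimates for antichains and trees in \cite{BDJST}.

\begin{lemma}[density]\label{lem-density}
Let $n\ge1$ and let $(J,\vartheta)$ be a tile. Let $\fP$ be the set of all pairs $(x,I)$ of level $n$ with $I\subset J$ and $d_I(Q(x),\vartheta)\le\lambda_{n-1}$, and let $E$ be the set of points $x$ occurring in $\fP$. Then $E$ is covered by a collection $\cL$ of disjoint dyadic subintervals of $J$ such that each $L\in\cL$ satisfies
\[
 \mu(E\cap L)\le2^{2-n}|L|
\]
and $L\subsetneq I$ for all $(x,I)\in\fP$ with $x\in L$. In particular, $\mu(E)\le2^{2-n}|J|$.
\end{lemma}

\begin{proof}
Consider the dyadic intervals that are contained in some interval occurring in $\fP$ but contain none of them. Let $\cL$ be the maximal ones. They cover $E$ and have the asserted inclusion property.

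Let $\hat L$ be the parent of $L\in\cL$. It is contained in an interval of $\fP$, so by maximality it contains $I'$ for some $(x',I')\in\fP$. Thus $\hat L\in\cG$, and $\fu=(\hat L,\vartheta)$ is a tile. It is not $(n-1)$-heavy, since otherwise $(x',I')$ would have level less than $n$. If $(x,I)\in\fP$ and $x\in L$, then $\hat L\subset I$, so $x\in E_{n-1}(\fu)$. Therefore $\mu(E\cap L)\le2^{1-n}|\hat L|$.
\end{proof}

\section{Proof of the Single Scale Proposition}\label{sec-single}

Split $f=f_1+f_2$ with $f_1=f\mathbf 1_{|f|\le2^{n/4}}$. By \eqref{eq-good} we have $W_nf_2\le2^{-(q-1)n/4}$. Since $\|f_1\|_2\le2^{n/4}$, it suffices to show
\begin{equation}\label{eq-single-L2}
 \int W_nf_1\,d\mu\lesssim2^{-n/2}\|f_1\|_2\,.
\end{equation}

Let $X$ be the set where $\cI_n(x)\neq\emptyset$. For $x\in X$ let $I(x)$ attain the maximum in $W_nf_1(x)$, and put $v_x=|I(x)|^{-1/2}e(Q(x))h_{I(x)}$. The left side of \eqref{eq-single-L2} equals $\int f_1V$, where $V=\int_Xc(x)v_x\,d\mu(x)$ for some unimodular function $c$.

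The functions $v_x$ and $v_{x'}$ have disjoint supports unless their intervals are nested. If $I(x')\subset I(x)$, then $h_{I(x)}h_{I(x')}$ is constant on each child of $I(x')$, and \eqref{ax-canc} gives
\[
 \Big|\int v_x\overline{v_{x'}}\Big|\le\frac{2^a}{|I(x)|}\big(1+d_{I(x')}(Q(x),Q(x'))\big)^{-1/a}\,.
\]
Fix $x$ and integrate over these $x'$ with respect to $\mu$. The points where the distance exceeds $\lambda_{n-1}$ contribute $O(2^{-n})$, because $\mu(I(x))\le|I(x)|$. The remaining points have measure at most $2^{2-n}|I(x)|$, by Lemma \ref{lem-density} for the tile $(I(x),Q(x))$. Integrating in $x$ and using symmetry, we find $\|V\|_2^2\lesssim2^{-n}$. This proves \eqref{eq-single-L2} and Proposition \ref{prop-single}.

\section{Proof of the Forest Proposition}\label{sec-forest}

Fix $n\ge1$. We select tree tops in Subsection \ref{subsec-tops} and distribute the pairs of level $n$ among them in Subsection \ref{subsec-share}. Single trees are estimated in Subsection \ref{subsec-tree}, and their correlations in Subsection \ref{subsec-orth}. The following observation is used twice.

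\begin{lemma}[harmonic sum]\label{lem-harmonic}
Let $V$ be a nonempty finite set. For $v\in V$ let $C_v$ be a finite set containing $v$, and assume that these sets are totally ordered by inclusion. Then $\sum_{v\in V}|C_v|^{-1}\le1+\log|V|$.
\end{lemma}

\begin{proof}
Enumerate $V$ so that $C_{v_1}\subset C_{v_2}\subset\cdots$. Then $|C_{v_j}|\ge j$.
\end{proof}

\subsection{Selection of tops}\label{subsec-tops}

Go through the $n$-heavy tiles in order of decreasing length. Keep a tile $\fv$ if
\begin{equation}\label{eq-sep}
 d_{J_\fv}(\vartheta_\fu,\vartheta_\fv)>2\lambda_n
\end{equation}
for all previously kept $\fu$ with $J_\fv\subset J_\fu$. Let $\fU$ be the set of kept tiles. Then \eqref{eq-sep} holds for all distinct $\fu,\fv\in\fU$ with $J_\fv\subset J_\fu$. Define
\[
 N:=\sum_{\fu\in\fU}\mathbf 1_{J_\fu}\,,\qquad \ell:=(1+\log^+N)\mathbf 1_{I_0}\,.
\]

\begin{lemma}[top count]\label{lem-count}
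For every integer $j\ge1$ we have $\int N^j\le j!\,2^{jn}$. Moreover, $\|\ell\|_2+\|\ell\|_{L^2(\mu)}\lesssim n$.
\end{lemma}

\begin{proof}
By \eqref{eq-sep} and \eqref{ax-half}, the sets $E_n(\fu)$ with $\fu\in\fU$ are pairwise disjoint. Hence for $J\in\cG$
\[
 \sum_{\fu\in\fU:\,J_\fu\subset J}|J_\fu|\le2^n\mu(J)\le2^n|J|\,.
\]
Applying this $j$ times gives
\[
 \int N^j\le j!\sum_{J_{\fu_1}\supset\dots\supset J_{\fu_j}}|J_{\fu_j}|\le j!\,2^{jn}\,.
\]
For $t>0$ the set $\{N>t\}$ is a disjoint union of intervals in $\cG$. So $\mu(\{N>t\})\le|\{N>t\}|\le2^n/t$, which implies the second claim.
\end{proof}

\subsection{Sharing the pairs among the tops}\label{subsec-share}

For $I\in\cI_n(x)$ define
\[
 \fU(x,I):=\{\fu\in\fU:\ I\subset J_\fu,\ d_I(Q(x),\vartheta_\fu)\le3\lambda_n\}\,,\qquad w(x,I):=|\fU(x,I)|^{-1}\,.
\]
The set $\fU(x,I)$ is nonempty by \eqref{eq-reach} and the selection rule. It grows as $I$ shrinks. We have
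\begin{equation}\label{eq-share}
 \sum_{I\in\cI_n(x)}S_If(x)=\sum_{\fu\in\fU}\ \sum_{\substack{I\in\cI_n(x)\\ \fu\in\fU(x,I)}}w(x,I)S_If(x)\,.
\end{equation}
Let $w_\fu(x)$ be the largest weight in the inner sum, or zero if that sum is empty. Apply Lemma \ref{lem-harmonic}, with $C_\fu$ the smallest of the sets $\fU(x,I)$ that contains $\fu$. This gives
\begin{equation}\label{eq-weights}
 \sum_{\fu\in\fU}w_\fu(x)\le\ell(x)\,.
\end{equation}

The tree with top $\fu$ is given by the chains
\[
 \cI_\fu(x):=\{I\in\cI_n(x):\ I\subset J_\fu,\ d_I(Q(x),\vartheta_\fu)\le2^{-n}\}\,.
\]
Where $\cI_\fu(x)\ne\emptyset$, put $g_\fu(x)=g(x)e(Q(x)(x)-\vartheta_\fu(x))$, and put $g_\fu=0$ elsewhere. For dyadic $J\subset J_\fu$ define
\[
 H_{\fu,J}(y):=\int g_\fu(x)\sum_{I\in\cI_\fu(x),\ I\subset J}w(x,I)\tilde h_I(x)h_I(y)\,dx\,.
\]
Finally, set $H_\fu:=H_{\fu,J_\fu}$ and $H:=\sum_{\fu\in\fU}e(\vartheta_\fu)H_\fu$.

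\begin{lemma}[reduction to trees]\label{lem-reduce}
The integral in \eqref{eq-forest} equals $\int fH+O(2^{-\epsilon n})$.
\end{lemma}

\begin{proof}
Fix $x$ and $\fu$. An interval in the inner sum of \eqref{eq-share} that is not in $\cI_\fu(x)$ satisfies $2^{-n}<d_I(Q(x),\vartheta_\fu)\le3\lambda_n$. By \eqref{ax-half} there are $O(n)$ such intervals. We use \eqref{eq-weights}, the bound $W_nf\le1$, Lemma \ref{lem-count} and Proposition \ref{prop-single}. The total contribution of these intervals is at most a constant times
\[
 n\int\ell\,W_nf\,d\mu\le n\|\ell\|_{L^2(\mu)}\Big(\int W_nf\,d\mu\Big)^{1/2}\lesssim n^22^{-\epsilon n/2}\,.
\]

For $I\in\cI_\fu(x)$, replace $Q(x)(y)$ in $S_If(x)$ by $\vartheta_\fu(y)+Q(x)(x)-\vartheta_\fu(x)$. By \eqref{ax-osc} and \eqref{eq-good}, the error is at most $d_I(Q(x),\vartheta_\fu)$. These errors sum to at most $2^{1-n}$ over $\cI_\fu(x)$. By \eqref{eq-weights} their total contribution is at most $2^{1-n}\int\ell\,d\mu\lesssim n2^{-n}$. What remains is $\int fH$.
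\end{proof}

\subsection{The tree estimate}\label{subsec-tree}

For $\fu\in\fU$ and dyadic $J\subset J_\fu$ let
\[
 \nu(\fu,J):=|\{\fv\in\fU:\ J\subset J_\fv,\ d_J(\vartheta_\fu,\vartheta_\fv)\le2\lambda_n\}|\ge1\,.
\]
The next lemma says that a tree is small wherever many tops are close to it.

\begin{lemma}[tree bound]\label{lem-tree}
For $1<r<\infty$ we have
\[
 \|H_{\fu,J}\|_r\lesssim2^{-n}\nu(\fu,J)^{-1}|J|^{1/r}\,.
\]
\end{lemma}

\begin{proof}
We may assume $J\in\cG$, since otherwise $H_{\fu,J}=0$. For $F\in L^{r'}$ define
\begin{equation}\label{eq-Sstar}
 S_*F(x):=\sup_{x\in I_1\subset I_2}\Big|\sum_{I_1\subset I\subset I_2}\tilde h_I(x)\int Fh_I\Big|\,.
\end{equation}
Since $|\tilde h_I|=|h_I|$, the function $\sum_I\tilde h_I\int Fh_I$ has the same dyadic square function as $F$. Each sum in \eqref{eq-Sstar} is a difference of two of its dyadic means. The square function inequality and the maximal theorem give $\|S_*F\|_{r'}\lesssim\|F\|_{r'}$.

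Let $I\in\cI_\fu(x)$ with $I\subset J$. Every $\fv$ counted by $\nu(\fu,J)$ satisfies $d_I(Q(x),\vartheta_\fv)\le2^{-n}+2\lambda_n$ and so lies in $\fU(x,I)$. Hence $w(x,I)\le\nu(\fu,J)^{-1}$.

Let $E$ and $\cL$ be as in Lemma \ref{lem-density} for the tile $(J,\vartheta_\fu)$. Only points of $E$ contribute to $H_{\fu,J}$. For $x\in E\cap L$ with $L\in\cL$, the contributing intervals form a chain and strictly contain $L$. The weight $w(x,I)$ is monotone along this chain. By summation by parts,
\[
 \Big|\sum_{I\in\cI_\fu(x),\ I\subset J}w(x,I)\tilde h_I(x)\int Fh_I\Big|
\]
is at most $\nu(\fu,J)^{-1}$ times the supremum \eqref{eq-Sstar} restricted to $I_1\supsetneq L$. This restricted supremum is constant on each child of $L$, so it is at most $2\langle S_*F\rangle_L$. Therefore
\[
 \Big|\int FH_{\fu,J}\Big|\le\frac2{\nu(\fu,J)}\sum_{L\in\cL}\mu(E\cap L)\langle S_*F\rangle_L\le\frac{2^{3-n}}{\nu(\fu,J)}\int_JS_*F\,.
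\]
H\"older's inequality and duality finish the proof.
\end{proof}

Define $B_\fu:=(MH_\fu+2^{-n})\mathbf 1_{J_\fu}$ and $B:=\sum_{\fu\in\fU}B_\fu$. Then $|H|\le B$ almost everywhere.

\begin{lemma}[crude forest bound]\label{lem-crude}
For every integer $j\ge2$ we have
\[
 \sum_{\fu\in\fU}\|B_\fu\|_j^j\lesssim2^{-(j-1)n}\qquad\text{and}\qquad\|B\|_j\lesssim1\,.
\]
\end{lemma}

\begin{proof}
The first bound follows from Lemma \ref{lem-tree} and $\int N\le2^n$. By H\"older's inequality, the Cauchy--Schwarz inequality and Lemma \ref{lem-count},
\[
 \int B^j\le\sum_{\fu\in\fU}\int_{J_\fu}N^{j-1}B_\fu^j\le\Big(\int N^{2j-1}\Big)^{1/2}\Big(\sum_{\fu\in\fU}\|B_\fu\|_{2j}^{2j}\Big)^{1/2}\lesssim1\,.\qedhere
\]
\end{proof}

\subsection{Almost orthogonality of the trees}\label{subsec-orth}

\begin{lemma}[forest correlation]\label{lem-corr}
We have $\|H\|_2^2\lesssim n2^{-n}$.
\end{lemma}

\begin{proof}
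By Lemma \ref{lem-crude}, the diagonal terms contribute $O(2^{-n})$. Let $\fu\ne\fv$ with $J_\fu\cap J_\fv\ne\emptyset$. By \eqref{ax-half}, the maximal dyadic intervals $J\subset J_\fu\cap J_\fv$ with $d_J(\vartheta_\fu,\vartheta_\fv)\le\lambda_n$ form a finite partition of $J_\fu\cap J_\fv$. Let $J_{\fu\fv}(y)$ be the one containing $y$.

Let $J$ be one of these intervals. By \eqref{eq-sep}, its parent is still contained in $J_\fu\cap J_\fv$, and the distance there exceeds $\lambda_n$. So \eqref{ax-canc} gives
\[
 \Big|\int_Je(\vartheta_\fu-\vartheta_\fv)\Big|\lesssim2^{-n}|J|\,.
\]
On $J$ we have $H_\fu=\langle H_\fu\rangle_J+H_{\fu,J}$ and $|\langle H_\fu\rangle_J|+2^{-n}\le B_\fu$, and likewise for $\fv$. Expand $H_\fu\overline{H_\fv}$ into four terms. We use the last display for the product of the two means, and Lemma \ref{lem-tree} with $r=2$ for the other three terms. This yields
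\begin{equation}\label{eq-corr}
 \Big|\int_Je(\vartheta_\fu-\vartheta_\fv)H_\fu\overline{H_\fv}\Big|
 \lesssim2^{-n}\int_J\Big(B_\fu B_\fv+\frac{B_\fu}{\nu(\fv,J)}+\frac{B_\fv}{\nu(\fu,J)}\Big)\,.
\end{equation}

Now fix $\fu$ and $y\in J_\fu$. For each $\fv\ne\fu$ with $y\in J_\fv$ define
\[
 C_\fv:=\{\fw\in\fU:\ J\subset J_\fw,\ d_J(\vartheta_\fu,\vartheta_\fw)\le\lambda_n\}\,,\qquad\text{where }J=J_{\fu\fv}(y)\,.
\]
We have $\fv\in C_\fv$, and $|C_\fv|\le\nu(\fv,J)$ by the triangle inequality. The sets $C_\fv$ are totally ordered by inclusion, because the intervals $J$ all contain $y$ and the set grows as $J$ shrinks. Lemma \ref{lem-harmonic} gives
\[
 \sum_{\fv}\nu(\fv,J_{\fu\fv}(y))^{-1}\le\ell(y)\,.
\]
We sum \eqref{eq-corr} over $J$, $\fu$ and $\fv$ and use symmetry. With Lemmas \ref{lem-count} and \ref{lem-crude} we obtain
\[
 \|H\|_2^2\lesssim2^{-n}\Big(1+\int B^2+\int B\ell\Big)\lesssim n2^{-n}\,.\qedhere
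\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-forest}]
Choose an integer $j>q'$. H\"older's inequality between Lemma \ref{lem-corr} and the bound $\|H\|_j\lesssim1$ of Lemma \ref{lem-crude} gives $\|H\|_{q'}\lesssim2^{-\epsilon n}$. Since $\|f\|_q\le1$, the proposition follows from Lemma \ref{lem-reduce}.
\end{proof}

\section{Proof of the Singular Scales Proposition}\label{sec-singular}

We return to the notation of Subsection \ref{subsec-scales}. Put $\eta:=2^{-l/(2b+1)}$. Since $T^{(l)}f\lesssim Mf$, we may assume $\eta\le1/16$.

The function $T^{(l)}f$ is a supremum of continuous functions, and hence of countably many of them. By monotone convergence it suffices to bound the operator $A$ with kernel
\[
 K(x,y)=\frac{e(\phi_x(y-x))}{y-x}\mathbf 1_{r_x<|y-x|\le2r_x}\,.
\]
Here $(\phi_x,r_x)$ is measurable with finite range, and $r_x=2^s$ for a singular scale $s$ of $\phi_x$ with index $l$. Let
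\[
 \Gamma(x,x'):=\int K(x,y)\overline{K(x',y)}\,dy
\]
be the kernel of $AA^*$. If $r_{x'}\le r_x$, then
\begin{equation}\label{eq-trivial}
 |\Gamma(x,x')|\lesssim r_x^{-1}\mathbf 1_{|x-x'|\le4r_x}\,.
\end{equation}
Let $Z_x$ be the set of $x'\in\R$ such that $x'-x$ has distance less than $12\eta r_x$ from a pole of $\phi_x$. Then $|Z_x|\le24m\eta r_x$. Outside this set, the phase chosen at $x$ cannot cancel the poles that cluster at $x'$.

\begin{lemma}[pole correlation]\label{lem-pole}
If $r_{x'}\le r_x$ and $x'\notin Z_x$, then $|\Gamma(x,x')|\lesssim\eta/r_x$.
\end{lemma}

\begin{proof}
We may assume $|x-x'|\le4r_x$. Write $r'=r_{x'}$, and let $\phin$, $\phout$, $\rho_\pm$ and $\Delta$ refer to $\phi_{x'}$ and the gap of $r'$. Since $r_x\le2^{-10}$, the function
\[
 \Phi(z):=\phi_x(x'-x+4r'z)-\phout(4r'z)-\phin(4r'z)
\]
belongs to $\cF^*$. Its first term is holomorphic for $|z|<3\eta$, because $x'\notin Z_x$. Its second term is holomorphic on $\D$ by \eqref{eq-gap}. By \eqref{eq-index}, the poles of the third term satisfy $|z|\le\rho_-/(4r')\le2^{-l}\le\eta$. Thus the circle $|z|=2\eta$ has distance at least $\eta$ from all poles of $\Phi$.

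Choose $\zeta$ with $|\zeta|=1/4$ and $|\phin(4r'\zeta)|=\Delta(r')$. As $\phin$ vanishes at infinity and $\zeta$ lies outside the circle, Cauchy's formula gives
\[
 2^l\le\Delta(r')=\Big|\frac1{2\pi i}\oint_{|z|=2\eta}\frac{\Phi(z)-\Phi(2\eta)}{z-\zeta}\,dz\Big|\le32\pi\eta^2\max_{|z|=2\eta}|\Phi'(z)|\,.
\]
Hence $|\Phi'(w)|\ge2^l$ for some $w$ on the circle. By Proposition \ref{prop-vdc}, for every interval $J\subset[-1/2,1/2]$,
\[
 \Big|\int_Je(\Phi)\Big|\lesssim(\eta^b2^l)^{-1/(b+1)}=\eta\,.
\]
The substitution $y=x'+4r'z$ turns $\Gamma(x,x')$ into the integral of $e(\Phi)$ against a function that is supported in $[-1/2,1/2]$ and has total variation $O(1/r_x)$. Integration by parts completes the proof.
\end{proof}

We use Lemma \ref{lem-pole} outside $Z_x$, and \eqref{eq-trivial} with H\"older's inequality on $Z_x$. For $g\in L^2$ this gives
\[
 \int_{r_{x'}\le r_x}|\Gamma(x,x')||g(x')|\,dx'\lesssim\eta Mg(x)+\eta^{1/3}\big(M|g|^{3/2}(x)\big)^{2/3}\,.
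\]
By symmetry and the maximal theorem, $\|A^*g\|_2^2\lesssim\eta^{1/3}\|g\|_2^2$. This proves Proposition \ref{prop-singular}.

\section{Proof of the van der Corput estimate}\label{sec-vdc}

Derivatives of the members of a definable family form a definable family, and so do their products with complex rational functions of bounded degree. We use two classical theorems. The first is uniform finiteness \cite[Chapter 3]{vdD}: the number of connected components of the members of a definable family of sets is bounded. The second is Schottky's theorem: a holomorphic function $V$ on $\D$ that omits $0$ and $1$ and has $|V(0)|\le1$ is bounded on $|z|\le1/2$ by an absolute constant.

\begin{lemma}[bounded valency]\label{lem-valency}
For a definable family of meromorphic functions on $\D$ there is an integer $v$ such that each nonconstant member takes each value in $\C\cup\{\infty\}$ at most $v$ times, counted with multiplicity.
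\end{lemma}

\begin{proof}
The level sets of the nonconstant members are discrete and belong to a definable family, so their cardinalities are bounded. If finitely many preimages of a value have total multiplicity $j$, then all sufficiently close values other than it are taken at $j$ or more distinct points.
\end{proof}

\begin{lemma}[units]\label{lem-unit}
Let $U$ be holomorphic and without zeros on $\D$. Assume that $U$ is constant or takes each value at most $v$ times. Then $|U(z)|\le C_v|U(z')|$ whenever $|z|,|z'|\le1/2$.
\end{lemma}

\begin{proof}
Normalize $U(0)=1$ and let $V$ be a holomorphic root of $U$ of order $v+1$. Since $U$ takes the value $2$ at most $v$ times, $V$ omits some $\omega$ with $\omega^{v+1}=2$. Schottky's theorem for $V/\omega$ bounds $U$ on $|z|\le1/2$. The same argument bounds $1/U$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-vdc}]
By Lemma \ref{lem-valency} there is $m\ge1$ such that each of $\Phi$, $\Phi'$ and $\Phi''$ has at most $m$ poles, and has at most $m$ zeros unless it vanishes identically. We may assume that $\lambda:=\eta^m|\Phi'(w)|\ge1$. Write
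\[
 \Phi'(z)=U(z)\frac{\prod_i(z-\beta_i)}{\prod_j(z-\alpha_j)}\,,
\]
where $\beta_i$ and $\alpha_j$ are the zeros and poles of $\Phi'$ in $\D$. The functions $U$ so obtained are holomorphic, have no zeros, and lie in one definable family. So Lemmas \ref{lem-valency} and \ref{lem-unit} apply to them uniformly.

Let $\delta=\lambda^{-1/(m+1)}$, and let $y\in J$ have distance at least $\delta$ from all $\alpha_j$ and $\beta_i$. Then
\[
 \frac{|y-\beta_i|}{|w-\beta_i|}\ge\frac{|y-\beta_i|}{|y-\beta_i|+1}\ge\frac\delta2\,,\qquad\frac{|w-\alpha_j|}{|y-\alpha_j|}\ge\frac\eta2\,.
\]
Hence $|\Phi'(y)|\gtrsim\delta^m\eta^m|\Phi'(w)|=\delta^{-1}$. The set of these $y$ is a union of $O(m)$ intervals on which $\Phi'$ is smooth and monotone. On each of them, one integration by parts bounds the integral of $e(\Phi)$ by $O(\delta)$. The rest of $J$ has measure $O(\delta)$. This completes the proof.
\end{proof}

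\end{document}
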